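\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage[margin=28mm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ov}{\overline}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title{Isolated singularities and symmetry of positive solutions of Hardy--Sobolev type systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the isolated singularities of positive solutions of the Lane--Emden system and of its versions with Hardy weights. The exponents range from the Serrin curve up to the Sobolev hyperbola of dimension $n-1$, and no symmetry or growth bound is assumed. Off the critical hyperbola, every non-removable singularity is asymptotic to the explicit homogeneous solution; this extends the Gidas--Spruck theorem on singularities to systems. On the critical hyperbola, it is asymptotically radial and comparable to that solution. For the Lane--Emden system the upper limit of the range is sharp. We also classify solutions in the punctured space, including all supercritical solutions in dimension three. The proofs rest on a bound for the Newtonian force across a hyperplane and on a Lyapunov function for the radial system.
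\end{abstract}

{\small\noindent{\bf Keywords:} Lane--Emden system, Hardy--Sobolev system, isolated singularities, radial symmetry, supercritical exponents.}

\section{Introduction and the main results}

The subject of this paper is the Hardy--Sobolev type system
\begin{equation}\label{sys}
-\Delta u=\frac{v^q}{|x|^{\sigma_1}},\qquad -\Delta v=\frac{u^p}{|x|^{\sigma_2}}\qquad\text{in }\Omega\setminus\{0\},
\end{equation}
where $n\ge3$, $p,q>0$, $pq>1$, $\sigma_1,\sigma_2\in[0,2)$, and $\Omega$ is $\R^n$ or a ball centered at the origin. For $\sigma_1=\sigma_2=0$ it is the Lane--Emden system. A \emph{solution} always means a pair of positive functions in $C^2(\Omega\setminus\{0\})$. Put
\[
a=\frac{2(q+1)-(\sigma_1+\sigma_2q)}{pq-1},\qquad b=\frac{2(p+1)-(\sigma_2+\sigma_1p)}{pq-1},\qquad \delta=a+b-(n-2).
\]
Then $a,b>0$, and \eqref{sys} is invariant under the dilations $(r^au(rx),r^bv(rx))$. The number $\delta$ has the sign of
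\[
\frac{n-\sigma_1}{q+1}+\frac{n-\sigma_2}{p+1}-(n-2),
\]
so the system is subcritical, critical or supercritical according as $\delta>0$, $\delta=0$ or $\delta<0$. As the second order case of results on integral systems, Villavert \cite{V} showed that $\max\{a,b\}<n-2$ is the exact condition for entire solutions to exist with some coefficients bounded between positive constants. He also showed that \eqref{sys} itself has no regular radial entire solution when $\delta>0$. The first of these conditions is also the one under which \eqref{sys} has the singular solution
\begin{equation}\label{star}
u_*=X_*|x|^{-a},\quad v_*=Y_*|x|^{-b},\qquad a\hat aX_*=Y_*^q,\quad b\hat bY_*=X_*^p,
\end{equation}
where $\hat a=n-2-a$ and $\hat b=n-2-b$. We ask whether \eqref{star} describes every isolated singularity.

The model for this question is the equation $-\Delta u=u^p$. Gidas and Spruck \cite{GS} proved two theorems about it for $\frac n{n-2}<p<\frac{n+2}{n-2}$: there is no entire solution, and every non-removable isolated singularity is asymptotic to the homogeneous radial solution. Caffarelli, Gidas and Spruck \cite{CGS} proved asymptotic symmetry up to the critical exponent and found the profiles there. Bidaut-V\'eron and V\'eron \cite{BVV} treated $\frac{n+2}{n-2}<p<\frac{n+1}{n-3}$, assuming $u\le C|x|^{-2/(p-1)}$. Zou \cite{Z} proved the symmetry of entire solutions in that range under the same bound.

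For the system, the analogue of the first Gidas--Spruck theorem is the Lane--Emden conjecture. It was proved for radial solutions in \cite{M} and for $n\le4$ in \cite{SZ,PQS,S}. A recent preprint of OpenAI \cite{O} proves it in general, with weights; see \cite{MW,LLZ,Le} for other orders. On the critical hyperbola, the entire solutions of the Lane--Emden system are classified in \cite{GHPY}, and the singular solutions in all of $\R^n\setminus\{0\}$ in \cite{HJZZ}.

Less is known about the analogue of the second theorem. Singularities below and on the Serrin curve $\max\{a,b\}=n-2$ are studied in \cite{BV} and \cite{MZ}. Above it there are results in cases which reduce to a single equation, such as the biharmonic case \cite{Y,JX}, and a Liouville theorem gives an upper bound \cite{PQS}. To our knowledge, the asymptotic behavior for general $(p,q)$ has remained open, even in the subcritical range. Two tools of the scalar theory are missing. The Kelvin transform produces weights with the wrong monotonicity when one exponent exceeds $\frac{n+2}{n-2}$, and the derivative of the natural energy in Emden--Fowler variables has no evident sign.

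We assume throughout, except in Theorem \ref{T3}, that
\begin{equation}\label{H}
\max\{a,b\}<n-2\qquad\text{and}\qquad \delta>-1 .
\end{equation}
The second condition says that $\frac{n-1-\sigma_1}{q+1}+\frac{n-1-\sigma_2}{p+1}>n-3$. It holds for all subcritical and critical exponents, and for all exponents if $n=3$. Our main result is the following.

\begin{theorem}\label{T1}
Let $(u,v)$ be a solution of \eqref{sys} in a punctured ball. Then either $u$ and $v$ extend continuously to the origin, or the following holds as $x\to0$.
\begin{enumerate}[(i)]
\item If $\delta\ne0$, then $|x|^au(x)\to X_*$ and $|x|^bv(x)\to Y_*$.
\item If $\delta=0$, then $|x|^au(x)$ and $|x|^bv(x)$ stay between two positive constants, and
\[
u(x)=(1+o(1))\,\ov u(|x|),\qquad v(x)=(1+o(1))\,\ov v(|x|),
\]
where the bar denotes the spherical mean.
\end{enumerate}
\end{theorem}

\begin{remark}
In case (ii), every limit of dilations of $(u,v)$ at the origin is a singular radial solution in $\R^n\setminus\{0\}$. Without weights, these are the homogeneous and Delaunay solutions of \cite{HJZZ}. We do not prove convergence to a single such solution.
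\end{remark}

The next theorem is the global counterpart.

\begin{theorem}\label{T2}
Let $(u,v)$ be a solution of \eqref{sys} in $\R^n\setminus\{0\}$, and suppose that one of the following holds:
\begin{enumerate}[(a)]
\item $u=O(|x|^{-a})$ and $v=O(|x|^{-b})$ at infinity;
\item $\frac1{p+1}+\frac1{q+1}>\frac{n-2}n$, as is the case whenever $\delta>0$;
\item $n=3$ and $\delta\neq0$.
\end{enumerate}
Then $u$ and $v$ are radial about a common point. This point is the origin, unless $\sigma_1=\sigma_2=0$ and the singularity is removable. Suppose further that $(u,v)\ne(u_*,v_*)$. If $\delta>0$, then $(u/u_*,v/v_*)$ tends to $(1,1)$ at the origin and to $(0,0)$ at infinity. If $\delta<0$, then $(u,v)$ is bounded, is determined by its center up to dilation, and is asymptotic to $(u_*,v_*)$ at infinity.
\end{theorem}

A bounded radial solution is known to exist when $\delta<0$; see \cite{BVG}. For $n=3$, the inequality $\delta<0$ implies \eqref{H}, and we obtain a complete list.

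\begin{corollary}
Let $n=3$ and $\delta<0$. Up to dilations, and translations if $\sigma_1=\sigma_2=0$, system \eqref{sys} has exactly two solutions in $\R^3\setminus\{0\}$: the singular solution \eqref{star} and the bounded radial solution.
\end{corollary}

The last theorem shows that the range $\delta>-1$ is sharp for the Lane--Emden system.

\begin{theorem}\label{T3}
Let $n\ge4$ and $\sigma_1=\sigma_2=0$. Every pair of exponents with $\delta=-1$ is a limit of pairs $(p,q)$ for which \eqref{sys} has a non-radial solution $\big(|x|^{-a}\phi(x/|x|),|x|^{-b}\psi(x/|x|)\big)$.
\end{theorem}

To prove symmetry, we cut the superlevel sets of the two sources into parallel segments and use the sign of the Newtonian force between two segments. This device comes from continuous Steiner symmetrization \cite{B,CHVY}, and a comparison of such segments also underlies \cite{O,MW,LLZ}. Our observation is that near an isolated singularity the total force across any hyperplane is bounded, whereas an asymmetry at scale $r$ would produce a force of order at least $r^{-1-\delta}$. Hence all blow-up limits are radial, before any pointwise bound is known. A Lyapunov function then identifies the limits; its form was suggested by the multipliers of Zames and Falb \cite{ZF}. The Liouville theorem of \cite{O} is used only in Theorem \ref{T2}(b) with $n\ge5$.

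Section \ref{S2} contains the basic estimates, the analysis of radial solutions and the symmetry of blow-up limits. Theorem \ref{T1} is proved in Section \ref{S3}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S4}. The letters $C$ and $c$ denote positive constants whose values may vary.

\section{Some preliminaries and the symmetry of blow-up limits}\label{S2}

\subsection{Preliminaries}
After a dilation we may assume $\Omega\supset B_4$. We write
\[
f=|x|^{-\sigma_2}u^p,\qquad g=|x|^{-\sigma_1}v^q,
\]
and note that $qb+\sigma_1=a+2$ and $pa+\sigma_2=b+2$. Let $\Gamma$ be the fundamental solution of $-\Delta$, and let $\ov u(z,r)$ be the mean of $u$ over $\partial B_r(z)$. We denote by $a_0\ge a$, $b_0\ge b$ and $\delta_0\ge\delta$ the values of $a,b,\delta$ for the unweighted system with the same $p,q$. With $R=|z|+r$, set
\[
\lambda(z,r)=R^{-a}(R/r)^{a_0},\qquad \mu(z,r)=R^{-b}(R/r)^{b_0},\qquad
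N(z,r)=\frac{\ov u(z,r)\,\ov v(z,r)}{\lambda(z,r)\,\mu(z,r)} .
\]
These factors satisfy $\lambda=r^2R^{-\sigma_1}\mu^q$ and $\mu=r^2R^{-\sigma_2}\lambda^p$.

\begin{lemma}\label{avg}
The equations hold in the sense of distributions in $\Omega$. If $B_{2r}(z)\subset\Omega$, then $\ov u(z,r)$, the mean of $u$ over $B_r(z)$ and $\inf_{B_r(z)}u$ are comparable, and
\[
r^{2-n}\int_{B_r(z)}g\le C\,\ov u(z,r)\le C\lambda(z,r).
\]
The same holds with $v,f,\mu$ in place of $u,g,\lambda$. The constants do not depend on the solution.
\end{lemma}

\begin{proof}
Both functions extend to positive superharmonic functions in $\Omega$, and the comparability is the weak Harnack inequality. Let $i,j$ be the infima of $u,v$ over $B_r(z)$. The lower bound for the Green function of $B_{2r}(z)$ gives
\[
i\ge cr^{2-n}\int_{B_r(z)}g\ge cr^2R^{-\sigma_1}j^q,
\]
and likewise $j\ge cr^2R^{-\sigma_2}i^p$. Thus $i/\lambda\ge c(j/\mu)^q\ge c(i/\lambda)^{pq}$, which yields $i\le C\lambda$ and $j\le C\mu$. An atom of $-\Delta u$ at the origin would give $\inf_{B_r}u\ge cr^{2-n}$, which is impossible because $a<n-2$. The same applies to $v$.
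\end{proof}

In particular, $N(z,r)$ is positive, bounded and continuous in $r$, and
\begin{equation}\label{dbl}
C^{-1}N(z,r)\le N(z,r')\le CN(z,r)\qquad\text{if } r\le r'\le2r\text{ and }B_{4r}(z)\subset\Omega .
\end{equation}

\begin{lemma}[Harnack inequality]\label{har}
Let $-\Delta u=k_1v^q$ and $-\Delta v=k_2u^p$ in $B_4$, where $K^{-1}\le k_i\le K$ and $0<u,v\le K$. Then $\sup_{B_1}u\le C_K\inf_{B_1}u$, and likewise for $v$.
\end{lemma}

\begin{proof}
Let $i,j$ be the infima of $u,v$ over $B_2$. As above, $\int_{B_2}u\le Ci$, $\int_{B_2}v\le Cj$ and $j^q\le Ci$. If $B_{2s}(x)\subset B_2$, the mean value inequality for $u$ and then for $v$ gives
\[
u(x)\le Cs^{-n}i+Cs^2\Big(s^{-n}j+s^2\sup_{B_{2s}(x)}u^p\Big)^q\le Cs^{-m}i+Cs^2\sup_{B_{2s}(x)}u,
\]
with $m=n(1+q)$. Let $x$ maximize $(2-|x|)^mu(x)$ in $B_2$, and take $s=\eta(2-|x|)$ with $\eta\le1/4$. The last supremum is at most $2^mu(x)$, so that term is absorbed if $\eta$ is small. Hence $(2-|x|)^mu(x)\le Ci$.
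\end{proof}

\begin{lemma}\label{rem}
If $|x|^au\to0$ and $|x|^bv\to0$ as $x\to0$, then $u$ and $v$ extend continuously to the origin.
\end{lemma}

\begin{proof}
Let $\phi(r)$ and $\psi(r)$ be the suprema of $|x|^au$ and $|x|^bv$ over $0<|x|\le r$. Since $-\Delta|x|^{-a}=a\hat a|x|^{-a-2}$, comparison in $B_r$ gives, for $0<\theta<1$,
\[
\phi(\theta r)\le C\psi(r)^q+\theta^a\phi(r),\qquad \psi(\theta r)\le C\phi(r)^p+\theta^b\psi(r).
\]
Fix $\kappa\in(1/q,p)$ and put $\omega=\max\{\phi,\psi^{1/\kappa}\}$. For a small fixed $\theta$ and all small $r$ we get $\omega(\theta r)\le\omega(r)/2$. So $u=O(|x|^{\eta-a})$ for some $\eta>0$, and $f=O(|x|^{p\eta-b-2})$. Then $v$ is bounded if $p\eta>b$, and $v=O(|x|^{p\eta-b})$ if $p\eta<b$. We continue with the two equations alternately, avoiding equality by decreasing $\eta$ slightly. Each cycle multiplies $\eta$ by $pq>1$, so one component is bounded after finitely many steps. As $\sigma_i<2$, so is the other, and $f,g\in L^s(B_1)$ for some $s>n/2$.
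\end{proof}

We also recall the Pohozaev identity; cf. \cite{M}. Let
\[
\gamma=\frac{\delta(pq-1)}{2(p+1)(q+1)},\qquad \alpha_1=\frac{n-\sigma_2}{p+1}-\gamma,\qquad \alpha_2=\frac{n-\sigma_1}{q+1}-\gamma,
\]
so that $\alpha_1+\alpha_2=n-2$. Define the \emph{flux}
\[
\mathcal P(r)=\int_{\partial B_r}\Big[r\Big(2u_\nu v_\nu-\nabla u\cdot\nabla v+\frac{uf}{p+1}+\frac{vg}{q+1}\Big)+\alpha_1uv_\nu+\alpha_2vu_\nu\Big]\,dS.
\]
The divergence theorem gives
\begin{equation}\label{poh}
\mathcal P(r_2)-\mathcal P(r_1)=\gamma\int_{B_{r_2}\setminus B_{r_1}}(uf+vg).
\end{equation}
This remains true if the two nonlinearities are multiplied by nonnegative constants. If $\delta=0$, then $(\alpha_1,\alpha_2)=(a,b)$, and the flux is a constant which is unchanged by dilations. Without weights, any point may serve as the center.

\subsection{Radial solutions}

\begin{lemma}\label{rad}
Let $(u,v)\neq(u_*,v_*)$ be a radial solution in $\R^n\setminus\{0\}$, and put $X=r^au$, $Y=r^bv$.
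\begin{enumerate}[(i)]
\item If $\delta>0$, then $(X,Y)\to(X_*,Y_*)$ as $r\to0$ and $(X,Y)\to(0,0)$ as $r\to\infty$.
\item If $\delta<0$, then $u,v$ are bounded and $(X,Y)\to(X_*,Y_*)$ as $r\to\infty$.
\item A bounded radial solution is unique up to dilation. If $\delta=\sigma_1=\sigma_2=0$, it satisfies $(X,Y)\to(0,0)$ as $r\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the variable $t=\log r$ the system reads
\begin{equation}\label{ode}
-X''+(a-\hat a)X'+a\hat aX=Y^q,\qquad -Y''+(b-\hat b)Y'+b\hat bY=X^p .
\end{equation}
By Lemma \ref{avg}, $X$ and $Y$ are bounded on $\R$. By \eqref{ode}, so are their first two derivatives. Let
\[
H=X'Y'+\frac{X^{p+1}}{p+1}+\frac{Y^{q+1}}{q+1}-a\hat aXY-2\delta X'Y .
\]
Using $a-\hat a+b-\hat b=2\delta$ and $b\hat b-a\hat a=\delta(a-b)$, we find
\[
H'=\delta\,Y\big[(a-b)X'-2X''\big].
\]
To obtain a sign, introduce $P=\hat a(aX-X')$ and $Q=a(\hat aX+X')$. They are nonnegative, because $u$ is nonincreasing and $r^{n-2}u$ is nondecreasing. By \eqref{ode},
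\[
Y^q-P=aX'-X''=P'/\hat a,\qquad Y^q-Q=-\hat aX'-X''=-Q'/a .
\]
Since $a\hat b-\hat ab=(n-2)(a-b)$, it follows that
\[
H'=\frac{\delta\,Y}{n-2}\big[(\hat a+\hat b)(Y^q-P)+(a+b)(Y^q-Q)\big].
\]
Therefore the function
\[
\mathcal E=H-\frac{\delta q}{(n-2)(q+1)}\Big[\frac{\hat a+\hat b}{\hat a}P^{1+1/q}-\frac{a+b}{a}Q^{1+1/q}\Big]
\]
satisfies
\begin{equation}\label{lyap}
\mathcal E'=\frac{\delta}{n-2}\Big[(\hat a+\hat b)(Y-P^{1/q})(Y^q-P)+(a+b)(Y-Q^{1/q})(Y^q-Q)\Big].
\end{equation}
Both terms in the bracket are nonnegative.

Let $\delta\ne0$. If $\mathcal E$ is constant along a solution, then $P=Q=Y^q$. Since $Q-P=(n-2)X'$, that solution is one of the constants $(0,0)$ and $(X_*,Y_*)$. At these points $\mathcal E$ equals, respectively,
\[
0\qquad\text{and}\qquad X_*^{p+1}\Big(\frac1{p+1}-\frac q{q+1}\Big)<0 .
\]
Now $\mathcal E$ is monotone and bounded, so it is constant on every limit of translates of $(X,Y)$ as $t\to\pm\infty$. By connectedness, $(X,Y)$ converges to one of the two constants at each end. The two limits differ, because the solution is not constant, and the sign of $\delta$ in \eqref{lyap} fixes their order. With Lemma \ref{rem}, this proves (i) and (ii).

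For (iii), take two bounded radial solutions and dilate one so that $u_1(0)=u_2(0)$. If $v_1(0)=v_2(0)$, they coincide by uniqueness for the integrated radial equations. If $v_1(0)>v_2(0)$, those equations show that $u_1-u_2$ decreases and $v_1-v_2$ increases for all $r$. This is impossible, since all four functions tend to zero at infinity.

Finally let $\delta=\sigma_1=\sigma_2=0$. By Lieb \cite{L}, the Hardy--Littlewood--Sobolev inequality with kernel $\Gamma$ and exponents $1+1/p$, $1+1/q$ has radially nonincreasing extremals. They give a radially nonincreasing solution with $\int(u^{p+1}+v^{q+1})<\infty$. Here $a=n/(p+1)$ and $b=n/(q+1)$, so $(X,Y)\to(0,0)$ at both ends. By Lemma \ref{rem}, this is the bounded solution.
\end{proof}

\subsection{The force across a hyperplane}
Let $F\ge0$ be integrable, compactly supported and continuous except at one point, and let $e$ be a unit vector. The \emph{segments} of $F$ are the components $I$ of the sets
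\[
\{F>t\}\cap(x'+\R e),\qquad t>0,\quad x'\in e^\perp .
\]
We ignore the line through the exceptional point. The symbol $\int\cdots dI$ means summation over the components followed by integration in $dx'\,dt$. Thus $\int\varphi F\,dx=\int(\int_I\varphi)\,dI$. Let $c_I$ be the $e$-coordinate of the midpoint of $I$. The segments of a second such function $G$ are denoted by $J$. For segments on different lines, put
\[
\Phi(I,J)=\int_I\int_J\partial_e\Gamma(x-y)\,dy\,dx .
\]
Then
\begin{equation}\label{sign}
\operatorname{sign}\Phi(I,J)=\operatorname{sign}(c_J-c_I).
\end{equation}
Indeed, let $k$ be the convolution of the indicators of the centered intervals of lengths $|I|$ and $|J|$, and let $d=c_I-c_J$. Then
\[
\Phi(I,J)=\int_0^\infty\partial_e\Gamma(se+x'-y')\,[k(d-s)-k(d+s)]\,ds .
\]
The first factor is negative, and $k$ is even and nonincreasing on $[0,\infty)$, so \eqref{sign} follows. We define the force across the hyperplane $\{x\cdot e=\ell\}$ by
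\[
\mathcal F(F,G;e,\ell)=\iint_{\min\{c_I,c_J\}<\ell<\max\{c_I,c_J\}}|\Phi(I,J)|\,dI\,dJ .
\]

Given a solution, let $T=\max_{\partial B_1}(f+g)$, $F=(f-T)_+\chi_{B_1}$, $G=(g-T)_+\chi_{B_1}$ and
\begin{equation}\label{K}
\mathcal K=1+T+\int_{B_1}\int_{B_2\setminus B_1}\frac{f(x)g(y)+g(x)f(y)}{|x-y|^{n-1}}\,dy\,dx .
\end{equation}
This number is finite by Lemma \ref{avg}. For a segment $I$ running from $x_-$ to $x_+$ in the direction $e$, write $[u]_I=u(x_+)-u(x_-)$.

\begin{lemma}[Force estimate]\label{force}
For all $e$ and $\ell$ we have $\mathcal F(F,G;e,\ell)\le C\mathcal K$. If $\ell>0$, then also
\begin{equation}\label{wt}
\int_{c_I>\ell}[u]_I\,dI+\int_{c_J>\ell}[v]_J\,dJ\le C\mathcal K ,
\end{equation}
and both integrands are nonnegative. The constant $C$ does not depend on the solution.
\end{lemma}

\begin{proof}
Write $u=\Gamma*G+h_1$ and $v=\Gamma*F+h_2$. The function $u-\Gamma*(g\chi_{B_2})$ is harmonic in $B_2$, and its $L^1(B_2)$ norm is at most $C$ by Lemma \ref{avg}. Also $0\le g-G\le T$ in $B_1$. Hence
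\[
|\nabla h_1(x)|\le C(1+T)+C\int_{B_2\setminus B_1}\frac{g(y)}{|x-y|^{n-1}}\,dy\qquad\text{in }B_1 .
\]
The same argument applies to $h_2$, so $\int(F|\nabla h_1|+G|\nabla h_2|)\le C\mathcal K$.

Let $\ell>0$ and $c_I>\ell$. Then $|x_+|>|x_-|$ and $f(x_+)=f(x_-)$, so
\begin{equation}\label{jump}
[u]_I=u(x_-)\big((|x_+|/|x_-|)^{\sigma_2/p}-1\big)\ge0 .
\end{equation}
Moreover $|x_+|>\ell$, so the level $t$ of $I$ is at most $\sup_{|x|\ge\ell}F$. The part of $F$ made up of these segments is therefore bounded. Since $G\in L^1$ and $\nabla\Gamma\in L^1_\loc$, the function $\Phi$ is absolutely integrable over $\{c_I>\ell\}$. The same statements hold for the segments with $c_J>\ell$.

Now integrate $\partial_eu$ over the segments with $c_I>\ell$ and $\partial_ev$ over those with $c_J>\ell$. As $\partial_e\Gamma$ is odd, we get
\[
\int_{c_I>\ell}[u]_I\,dI+\int_{c_J>\ell}[v]_J\,dJ\le\iint\big(\chi_{\{c_I>\ell\}}-\chi_{\{c_J>\ell\}}\big)\Phi(I,J)\,dI\,dJ+C\mathcal K .
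\]
By \eqref{sign}, the double integral is at most $-\mathcal F(F,G;e,\ell)$. This proves both estimates for $\ell>0$. For $\ell<0$ replace $e$ by $-e$, and for $\ell=0$ use Fatou's lemma.
\end{proof}

The next lemma turns a small force into symmetry and strong convergence. It requires no pointwise bounds.

\begin{lemma}\label{sym}
Let $F_k,G_k\ge0$ be integrable, compactly supported and continuous except at one point. Suppose that they converge vaguely to Radon measures $\ff,\fg$ with support $\R^n$, and that $(\ff+\fg)(B_L)=o(L^n)$ as $L\to\infty$. Suppose also that $\mathcal F(F_k,G_k;e,\ell)\to0$ for all $e$ and $\ell$. Then $\ff$ and $\fg$ are radial about a common point $y_0$. Away from $y_0$ they have radially nonincreasing densities, and the convergence holds in $L^1_\loc(\R^n\setminus\{y_0\})$.
\end{lemma}

\begin{proof}
Fix $e$. To each $(x,t)$ with $0<t<F_k(x)$ assign the triple $(x,s_-,s_+)$, where $s_\pm$ are the $e$-coordinates of the ends of the segment of level $t$ through $x$. Let $\pi_k$ be the image of $dx\,dt$ in the locally compact space
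\[
\Xi=\{(x,s_-,s_+)\in\R^n\times[-\infty,\infty]^2:\ s_-\le x\cdot e\le s_+\}.
\]
Define $\pi_k'$ from $G_k$ in the same way. Along a subsequence these measures converge vaguely to $\pi,\pi'$, whose $x$-marginals are $\ff,\fg$. Call a point of $\Xi$ \emph{finite} if $s_\pm$ are finite. Such a point determines a segment, possibly of length zero.

\medskip\noindent{\bf Step 1.} \emph{For almost every $e$, any such limits $\pi,\pi'$ are carried by finite points.}
For $\rho>L$, let $Z_\rho(e)=\{x'+se:\ x'\in e^\perp,\ |x'|\le L,\ \rho\le s\le2\rho\}$. A segment which meets $B_L$ and has $s_+>2\rho$ crosses this cylinder. Hence $\pi_k\{|x|<L,\ s_+>2\rho\}\le\frac{2L}\rho\int_{Z_\rho(e)}F_k$, and
\[
\pi\{|x|<L,\ s_+=\infty\}\le2L\liminf_{\rho\to\infty}\rho^{-1}\ff(Z_\rho(e)).
\]
The integral of $\rho^{-1}\ff(Z_\rho(e))$ over $e\in S^{n-1}$ is at most $C_L\rho^{-n}\ff(B_{3\rho})$, which tends to zero. By Fatou's lemma the right side vanishes for almost every $e$. The same applies to $s_-$ and to $\pi'$. From now on we use only such directions.

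\medskip\noindent{\bf Step 2.} \emph{All limiting segments have their midpoints on one hyperplane.}
For two finite points on different lines, let $\Psi$ be the mean of $\partial_e\Gamma(x-y)$ over the two segments. This function is continuous. It vanishes only when $c_I=c_J$, by \eqref{sign} and its evident analogue for segments of length zero. Let $\Psi_\ell$ equal $|\Psi|$ on those pairs for which $\ell$ lies strictly between $c_I$ and $c_J$, and $0$ elsewhere in $\Xi\times\Xi$. It is lower semicontinuous, so
\[
\iint\Psi_\ell\,d\pi\,d\pi'\le\liminf_k\iint\Psi_\ell\,d\pi_k\,d\pi'_k=\liminf_k\mathcal F(F_k,G_k;e,\ell)=0 .
\]
Thus $c_I=c_J$ for any two finite points of $\operatorname{supp}\pi$ and $\operatorname{supp}\pi'$ which lie on different lines. Each support contains finite points on infinitely many lines, so all the midpoints lie on one hyperplane $\Pi_e$ orthogonal to $e$.

\medskip\noindent{\bf Step 3.} \emph{Symmetry.}
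Under $\pi_k$, the point $x$ is uniformly distributed on its segment. The same holds under $\pi$. Indeed, averaging in $x$ along the segment preserves the continuous functions with compact support in the finite part of $\Xi$, and it does not change their $\pi_k$-integrals. So $\ff$ is a superposition of uniform distributions on segments bisected by $\Pi_e$, and so is $\fg$.

Consequently both measures are symmetric about $\Pi_e$. The convolution of either with a Gaussian has an $e$-derivative which is positive before $\Pi_e$, zero on it and negative after it. The hyperplanes of $n$ independent directions meet at a point $y_0$, which is then a critical point of these convolutions. Hence every $\Pi_e$ contains $y_0$, and $\ff,\fg$ are radial about $y_0$. Their convolutions with all Gaussians are radially nonincreasing, so they have radially nonincreasing densities away from $y_0$.

\medskip\noindent{\bf Step 4.} \emph{Strong convergence.}
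Let $D'$ be a closed ball disjoint from $\Pi_e$, and $D$ a smaller concentric ball. For small $\eta$ and $|s|\le\eta$,
\[
\int_D|F_k(x+se)-F_k(x)|\,dx\le2\pi_k\big\{x\in D':\ \operatorname{dist}(x\cdot e,\{s_-,s_+\})\le\eta\big\}.
\]
The set on the right is compact. Its $\pi$-measure tends to zero with $\eta$, because the limiting segments which meet $D'$ have positive length and $x$ is uniformly distributed on them. Near any point other than $y_0$ this estimate is available for $n$ independent directions. The Kolmogorov--Riesz theorem then gives a subsequence converging in $L^1$ near that point. The argument applies to every subsequence, and also to $G_k$.
\end{proof}

\subsection{Blow-up limits}
Fix a solution. We call $(z_k,r_k)$ a \emph{blow-up sequence} if $R_k=|z_k|+r_k\to0$. With $\lambda_k=\lambda(z_k,r_k)$ and $\mu_k=\mu(z_k,r_k)$, put
\[
u_k(y)=\lambda_k^{-1}u(z_k+r_ky),\qquad v_k(y)=\mu_k^{-1}v(z_k+r_ky),\qquad w_k(y)=|z_k+r_ky|/R_k .
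\]
Then $-\Delta u_k=g_k:=w_k^{-\sigma_1}v_k^q$ and $-\Delta v_k=f_k:=w_k^{-\sigma_2}u_k^p$. Along a subsequence, $w_k\to w=|\zeta+\tau y|$ with $\tau\ge0$ and $|\zeta|+\tau=1$. If $\tau=0$, the limit system is the unweighted one. If $\tau>0$, it becomes \eqref{sys} after a translation and multiplication of the unknowns by constants.

\begin{lemma}\label{blow}
Along a subsequence, $(u_k,v_k)\to(U,V)$ in $L^1_\loc(\R^n)$, and the spherical means converge. If $N(z_k,r_k)\to0$, then $U=V=0$. Otherwise $U,V$ are positive, are radial about a common point $y_0$, and solve the limit system classically away from $y_0$. If moreover $\tau>0$ and $\sigma_1+\sigma_2>0$, then $y_0=-\zeta/\tau$.
\end{lemma}

\begin{proof}
By Lemma \ref{avg}, $u_k$ and $v_k$ are bounded in $L^1_\loc$, and $\int_{B_L}(f_k+g_k)\le CL^{n-2}$ for $L\ge1$ and large $k$. So we may assume that $u_k,v_k$ converge in $L^1_\loc$ and almost everywhere to superharmonic functions $U,V\ge0$. The spherical means are monotone in the radius and those of the limits are continuous, so they converge too. By Fatou's lemma,
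\[
\fg:=-\Delta U\ge w^{-\sigma_1}V^q,\qquad \ff:=-\Delta V\ge w^{-\sigma_2}U^p .
\]
Hence $U,V$ are both zero or both positive, according as $\lim N(z_k,r_k)$ is zero or positive.

In the second case $\ff$ and $\fg$ have full support. Rescale the functions of Lemma \ref{force} by
\[
F_k(y)=r_k^2\mu_k^{-1}F(z_k+r_ky),\qquad G_k(y)=r_k^2\lambda_k^{-1}G(z_k+r_ky).
\]
Then $f_k-F_k\to0$ and $g_k-G_k\to0$ locally uniformly. A change of variables gives
\[
\mathcal F(F_k,G_k;e,\ell)\le\frac{C\mathcal K}{r_k^{n-3}\lambda_k\mu_k}=C\mathcal K\,R_k^{1+\delta}\Big(\frac{r_k}{R_k}\Big)^{1+\delta_0}\longrightarrow0,
\]
because $\delta_0\ge\delta>-1$. So Lemma \ref{sym} applies. By the strong convergence, the two inequalities above are equalities away from $y_0$, with locally bounded right sides. This gives the regularity, and it forces a singular point of the weights to be $y_0$. Finally, $U$ and $V$ are radial by the Riesz decomposition.
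\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

The main step is the upper bound of Lemma \ref{up}. In the critical case we need first to describe the solution at scales where $N$ is small. The use of the sign of the Pohozaev flux for this purpose follows the scalar blow-up analysis; see \cite{KMPS}.

\begin{lemma}\label{neck}
Let $\delta=0$, and let $(z_k,r_k)$ be a blow-up sequence with $N(z_k,r_k)\to0$. Assume $z_k=0$ if $\sigma_1+\sigma_2>0$. Suppose that for some $\eta,c>0$:
\begin{enumerate}[(a)]
\item $(u_k,v_k)$ is smooth and locally uniformly bounded in $B_\eta\setminus\{0\}$, with zero flux there;
\item for each $\rho\in(0,1)$, we have $N(z_k,\rho r_k)\ge cN(z_k,r_k)$ for large $k$.
\end{enumerate}
Then, along a subsequence, $u_k/\ov u_k(0,1)$ and $v_k/\ov v_k(0,1)$ converge in $L^1_\loc(\R^n)$ to positive radial functions which are unbounded at the origin and smooth elsewhere. Moreover
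\begin{equation}\label{tail}
\lim_{L\to\infty}\lim_{k\to\infty}\frac{N(z_k',Lr_k)}{N(z_k',r_k)}=0
\end{equation}
for $z_k'=z_k$ and, in the unweighted case, whenever $(z_k'-z_k)/r_k$ converges.
\end{lemma}

\begin{proof}
For the centers in question, $N(z,r)=r^{n-2}\ov u(z,r)\ov v(z,r)$. The normalized pair solves the system with its right sides multiplied by
\[
c_{1k}=\ov v_k(0,1)^q/\ov u_k(0,1),\qquad c_{2k}=\ov u_k(0,1)^p/\ov v_k(0,1).
\]
These numbers are bounded by Lemma \ref{avg}, and $c_{1k}^{p+1}c_{2k}^{q+1}=N(z_k,r_k)^{pq-1}\to0$. By symmetry we may assume $c_{1k}\to0$ and $c_{2k}\to c_2\ge0$. A subsequence of the normalized pairs converges in $L^1_\loc$ to positive superharmonic functions $U,V$ with $-\Delta V\ge c_2|y|^{-\sigma_2}U^p$ in $\R^n$. By Lemma \ref{har} the convergence is in $C^2_\loc(B_\eta\setminus\{0\})$. In that set $\Delta U=0$, $-\Delta V=c_2|y|^{-\sigma_2}U^p$, and the flux is zero.

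The Riesz decomposition gives
\[
U=U_0+h,\qquad V=m'|y|^{2-n}+V_0+W,\qquad U_0=m|y|^{2-n},\qquad V_0=c_2\Gamma*(|y|^{-\sigma_2}U_0^p).
\]
Here $m,m'\ge0$, the functions $h,W\ge0$ are superharmonic in $\R^n$, $h$ is harmonic in $B_\eta$, and
\begin{equation}\label{W}
-\Delta W\ge c_2|y|^{-\sigma_2}(U^p-U_0^p),\qquad\text{with equality in }B_\eta .
\end{equation}
If $c_2m=0$, then $V_0=0$ and the right side of \eqref{W} is $O(|y|^{-\sigma_2})$ near $0$. If $c_2m>0$, the finiteness of $V_0$ forces $\theta:=(n-2)p+\sigma_2\in(2,n)$. In that case $V_0$ is a multiple of $|y|^{2-\theta}$, and the right side of \eqref{W} is $O(|y|^{n-2-\theta})$. In both cases $W$ is continuous at $0$ and $|y||\nabla W|\to0$ there.

We evaluate the flux on $\partial B_r$ as $r\to0$. Apart from the term in $U^{p+1}$, it is bilinear in $(U,V)$. The pair $(U_0,m'|y|^{2-n})$ contributes zero, since $a+b=n-2$. If $c_2m>0$, the flux of the solution $(U_0,V_0)$ is constant and is a multiple of $r^{2-\theta}$, so it vanishes. The contributions of $(h,V_0)$, of $(h,W)$ and of $c_2(U^{p+1}-U_0^{p+1})$ tend to zero. The two remaining pairs give
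\[
0=-(n-2)|S^{n-1}|\,\big(b\,mW(0)+a\,m'h(0)\big).
\]
Thus $mW(0)=m'h(0)=0$.

If $m=0$, then $r^{n-2}\ov U(0,r)\ov V(0,r)\to m'h(0)=0$ as $r\to0$, contrary to (b). So $m>0$, and $W\equiv0$ by the minimum principle. If $c_2>0$, then \eqref{W} gives $h\equiv0$. If $c_2=0$, then $m'>0$ because $V>0$, and again $h\equiv0$. Therefore $U=U_0$ and $V=m'|y|^{2-n}+V_0$. In particular $|y|^{n-2}UV\to0$ at infinity, which gives \eqref{tail}.
\end{proof}

\begin{lemma}\label{up}
Near the origin, $u\le C|x|^{-a}$ and $v\le C|x|^{-b}$.
\end{lemma}

\begin{proof}
Let
\[
M(x)=|x|^{-1}\big[(|x|^au)^{1/a_0}+(|x|^bv)^{1/b_0}\big],
\]
and suppose that $|x_k|M(x_k)\to\infty$ for some $x_k\to0$. We use the doubling argument of \cite{PQS}. Let $z_k$ maximize $(|x_k|/2-|x-x_k|)M(x)$ in $B_{|x_k|/2}(x_k)$, and put $r_k=1/M(z_k)$. Then $r_k=o(|z_k|)$, and $M\le2/r_k$ in $B_{L_kr_k}(z_k)$ for some $L_k\to\infty$. Since
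\[
r_kM(z_k+r_ky)=w_k^{a/a_0-1}u_k^{1/a_0}+w_k^{b/b_0-1}v_k^{1/b_0},
\]
a subsequence of $(u_k,v_k)$ converges locally uniformly to a bounded positive entire solution $(U,V)$ of the unweighted system. It is radial by Lemma \ref{blow}, and it tends to zero at infinity by the bounds on its means. We distinguish four cases.

\medskip\noindent{\bf Case 1:} $\delta_0>0$. The subcritical Lane--Emden system has no such radial solution (\cite{M,SZ}, or \cite[Theorem 5]{V}), a contradiction.

\medskip\noindent{\bf Case 2:} $\delta_0<0$. Now Lemma \ref{rad}(ii) applies to both \eqref{sys} and the unweighted system. Let $N_*$ be the smaller of the two corresponding values of $X_*Y_*$. By Lemma \ref{blow}, any blow-up sequence $(z_k,\rho_k)$ with a nonzero limit satisfies
\begin{equation}\label{pers}
\lim_{L\to\infty}\lim_{k\to\infty}N(z_k,L\rho_k)\ge N_* .
\end{equation}
We claim that for some $c,r_0>0$ and all large $k$,
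\begin{equation}\label{nondeg}
N(z_k,r)\ge c\qquad\text{for }r_k\le r\le r_0 .
\end{equation}
Otherwise, along a subsequence, $N(z_k,r_k')\to0$ with $r_k\le r_k'\to0$. Fix a positive $\varepsilon$ less than both $N_*$ and $\lim N(z_k,r_k)$. Let $\rho_k$ be the largest radius in $[r_k,r_k']$ at which $N(z_k,\cdot)=\varepsilon$. By \eqref{dbl}, $r_k'/\rho_k\to\infty$. So $N(z_k,L\rho_k)\le\varepsilon$ for each $L\ge1$ and large $k$, contrary to \eqref{pers}.

Letting $k\to\infty$ in \eqref{nondeg}, we get $N(0,r)\ge c$ for $0<r\le r_0$. Consider a limit of the blow-up sequence $(0,|z_k|)$, with $z_k/|z_k|\to y_1$. By the two lower bounds, the product of its spherical means is unbounded on small spheres about $0$, and also about $y_1$. But by Lemma \ref{blow} the limit is locally bounded away from a single point.

\medskip\noindent{\bf Case 3:} $\delta_0=0$ and $\sigma_1+\sigma_2>0$. We may assume $\sigma_2>0$. Choose $t_1>0$ and $L>1$ so that $U^p>2t_1$ on $\ov{B_1}$ and $U^p<t_1$ on $\partial B_L$. For large $k$ the same inequalities hold for the rescaled function $F_k$. Take $e=z_k/|z_k|$, and consider the segments of $F_k$ which meet $B_{1/2}$ and have level in $(t_1,2t_1)$. They lie in $B_L$ and have length at least $1$.

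In the original variables these segments have $c_I>|z_k|/2$, and their total measure $\int dI$ is at least $cr_k^{n-3}\mu_k$. By \eqref{jump}, each satisfies $[u]_I\ge c\lambda_kr_k/|z_k|$. So \eqref{wt}, with $\ell=|z_k|/2$, gives the contradiction
\[
C\mathcal K\ge r_k^{n-2}\lambda_k\mu_k/|z_k|\ge R_k^{-1-\delta}\longrightarrow\infty .
\]

\medskip\noindent{\bf Case 4:} $\delta=\sigma_1=\sigma_2=0$. In this case we keep only the points $x_k$, and reuse the letters $z_k,r_k$. By Lemma \ref{avg} there is $K$ such that $|y-y_0|(U^{1/a}+V^{1/b})\le K/2$ for every entire solution which is radial about $y_0$. Call a blow-up sequence $(z_k,r_k)$ a \emph{spike} if, for some $\eta>0$, the closed balls $D_k=\ov{B_{\eta r_k}(z_k)}$ avoid the origin and
\[
|x-z_k|M(x)\le K\ \text{ on }D_k,\qquad r_k\max_{D_k}M\to\infty .
\]

\noindent{\bf Step 1.} \emph{A spike satisfies the hypotheses of Lemma \ref{neck}.}
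Condition (a) holds because the solution is smooth in $D_k$. Let $s_k=1/\max_{D_k}M$; the maximum is attained within distance $Ks_k$ of $z_k$. So every limit of the blow-up sequence $(z_k,s_k)$ is a bounded positive radial solution. Let $\rho_k$ minimize $N(z_k,\cdot)$ on $[s_k,r_k]$. By Lemma \ref{rad}(iii), $N(z_k,\rho_k)\to0$, and hence $\rho_k/s_k\to\infty$. If $\rho_k/r_k\to0$ along a subsequence, then Lemma \ref{neck} applies to $(z_k,\rho_k)$, and \eqref{tail} contradicts the choice of $\rho_k$. So $\rho_k\ge cr_k$, and \eqref{dbl} gives both $N(z_k,r_k)\to0$ and (b).

It follows that there are no two spikes $(z_k,r_k)$ and $(z_k',r_k)$ with $(z_k'-z_k)/r_k\to y\ne0$. Indeed, their normalizing constants would be comparable, so the first normalized limit would be singular at $y$ as well as at $0$.

\medskip\noindent{\bf Step 2.} \emph{Separation.} For $0<|x|<1$ define
\[
\varrho(x)=\sup\big\{r\le|x|/2:\ \text{for some } z\in\R^n,\ |\xi-z|M(\xi)\le K\text{ for all }\xi\in B_r(x)\big\}.
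\]
This function is positive and $1$-Lipschitz. We claim that $\varrho(x)\ge c|x|$ near the origin.

Call $y_1$ a \emph{concentration point} of a blow-up sequence $(\xi_k,r_k)$ if the rescaled solutions fail to be uniformly bounded in every neighborhood of $y_1$. Suppose that $y_1$ is such a point and $\varrho(\xi_k+r_ky_1)>\eta r_k$ for some $\eta>0$. Let $z_k$ be the point which the definition of $\varrho$ provides for the ball $B_{\eta r_k}(\xi_k+r_ky_1)$. Then, along a subsequence, $(z_k-\xi_k)/r_k\to y_1$ and $(z_k,r_k)$ is a spike.

If the claim fails, the doubling argument for $1/\varrho$ gives $\xi_k\to0$ and $r_k=\varrho(\xi_k)=o(|\xi_k|)$ such that $\varrho\ge r_k/2$ in $B_{L_kr_k}(\xi_k)$, with $L_k\to\infty$. We show that nevertheless $\varrho(\xi_k)\ge2r_k$ along a subsequence.

If $(\xi_k,r_k)$ has no concentration point, a subsequence of the rescaled solutions converges locally uniformly to zero or to a solution radial about some $y_0$. By the choice of $K$, the point $z=\xi_k+r_ky_0$ works for $B_{2r_k}(\xi_k)$; if the limit is zero, take $y_0=0$. If there is a concentration point $y_1$, pass to a subsequence which yields a spike $(z_k,r_k)$, with $\eta=1/4$. By Step 1 there is no other concentration point, and the rescaled solutions tend to zero locally uniformly away from $y_1$. So $z=z_k$ works for $B_{2r_k}(\xi_k)$. This proves the claim.

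\medskip\noindent{\bf Step 3.} \emph{Conclusion.} Put $r_k=|x_k|$. The blow-up sequence $(0,r_k)$ has a concentration point on the unit sphere, and by Step 2 a subsequence yields a spike there. By Steps 1 and 2 this subsequence has no other concentration point in $\R^n\setminus\{0\}$, and its limit is zero. So the rescaled solutions tend to zero in $C^1$ near $\partial B_2$, and the flux of $(u,v)$ about the origin vanishes.

Let $\rho_k$ minimize $N(0,\cdot)$ on $[r_k,1]$. Then $N(0,\rho_k)\le N(0,r_k)\to0$, so $\rho_k\to0$. By \eqref{dbl}, and \eqref{tail} for the spike with $z_k'=0$, we have $\rho_k/r_k\to\infty$. Hence for every $L>0$,
\begin{equation}\label{min}
N(0,L\rho_k)\ge N(0,\rho_k)\qquad\text{for large }k .
\end{equation}
If $(0,\rho_k)$ has a concentration point other than the origin, it yields a spike, to which Lemma \ref{neck} applies. If it has none, Lemma \ref{neck} applies to $(0,\rho_k)$ itself. In both cases \eqref{tail}, with $z_k'=0$, contradicts \eqref{min}.
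\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T1}]
By Lemma \ref{up}, the limits of blow-up sequences $(0,r_k)$ are attained in $C^1_\loc(\R^n\setminus\{0\})$. If $N(0,r)\to0$ as $r\to0$, all these limits vanish, and Lemma \ref{rem} shows that the singularity is removable. So assume $\limsup_{r\to0}N(0,r)>0$. We claim that $\liminf_{r\to0}N(0,r)>0$.

If not, fix a small $\varepsilon\in(0,X_*Y_*)$. There are radii $r_k<\rho_k<r_k'\to0$ such that $N(0,\cdot)\le\varepsilon$ on $[r_k,r_k']$, with equality at both ends, while the minimum over this interval is attained at $\rho_k$ and tends to zero. By \eqref{dbl}, $\rho_k/r_k\to\infty$ and $r_k'/\rho_k\to\infty$.

If $\delta<0$, a limit of $(0,r_k)$ is a positive radial solution with $N(0,\cdot)\le\varepsilon$ on $[1,\infty)$. This contradicts Lemma \ref{rad}(ii). If $\delta>0$, a limit of $(0,r_k')$ is a positive radial solution with $N(0,\cdot)\le\varepsilon$ on $(0,1]$. By Lemma \ref{rad}(i) it is singular at its center, which must be the origin, and $N(0,r)\to X_*Y_*$ there. This is again a contradiction. If $\delta=0$, the limit of $(0,\rho_k)$ is zero, so the flux vanishes. Then Lemma \ref{neck} applies to $(0,\rho_k)$, and \eqref{tail} contradicts the choice of $\rho_k$. The claim follows.

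Thus every limit of dilations at the origin has $N(0,r)\ge c$ for all $r>0$. It is singular at the origin, and so it is radial about the origin by Lemma \ref{blow}. On the unit sphere, every sequence of dilations with $r\to0$ therefore has a subsequence converging uniformly to a pair of positive constants. This proves (ii). If $\delta\ne0$, Lemma \ref{rad} shows that $(u_*,v_*)$ is the only radial solution with $XY\ge c$, which proves (i).
\end{proof}

\section{Proof of Theorems \ref{T2} and \ref{T3}}\label{S4}

For a solution in $\R^n\setminus\{0\}$, let $\mathcal K(r)$ be the number \eqref{K} for its dilation by $r$.

\begin{lemma}\label{good}
Under any of the hypotheses (a), (b), (c) of Theorem \ref{T2}, $\liminf_{r\to\infty}\mathcal K(r)<\infty$.
\end{lemma}

\begin{proof}
Under (a), the dilated sources are uniformly bounded on $B_2\setminus B_1$, and Lemma \ref{avg} gives the result. Under (b), the unweighted system has no positive entire solution, by \cite{SZ,S} for $n\le4$ and by \cite{O} in general. If $|x|M(x)$ were unbounded at infinity, the doubling argument in Lemma \ref{up} would produce one. So (b) implies (a).

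Assume (c). We use the Pohozaev identity on well chosen spheres, as in \cite{SZ,S}. All constants below are independent of the solution. For $0\le s\le1/2$, let
\[
D_s=\{1-s<|x|<2+s\},\qquad E(s)=1+\int_{D_s}(uf+vg).
\]
Let $\varepsilon=1/(2p+2q+4)$. Interpolating between the $L^1$ bounds of Lemma \ref{avg} and the bound $\int_{D_s}(f^{1+1/p}+g^{1+1/q})\le CE(s)$, we find $m>1$ such that
\[
\|f\|_{L^m(D_s)}+\|g\|_{L^m(D_s)}\le CE(s)^\varepsilon .
\]
For $0\le s<s+d\le1/2$, interior estimates and Lemma \ref{avg} then give
\begin{equation}\label{cz}
\|u\|_{W^{2,m}(D_{s+d/2})}+\|v\|_{W^{2,m}(D_{s+d/2})}\le Cd^{-C}E(s+d)^\varepsilon .
\end{equation}
Each of the two components of $D_{s+d/2}\setminus D_s$ contains a sphere about the origin on which the $L^m$ norms of $u,v$ and of their first two derivatives obey a bound of the same form. On a two-dimensional sphere, $W^{2,m}\subset L^\infty$ and $W^{1,m}\subset L^2$. This controls every term of the flux. Since $\gamma\neq0$, \eqref{poh} yields
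\[
E(s)\le Cd^{-C}E(s+d)^{\varepsilon(p+q+2)}=Cd^{-C}E(s+d)^{1/2}.
\]
Iterating along $s_j=1/2-2^{-j-2}$, $j\ge0$, and using $E(1/2)<\infty$, we get $E(1/4)\le C$.

Given $x$ and $y$, the radii $r$ with $|x|<r\le|y|$ form a set of length at most $|x-y|$. We use this when $|x|>3/4$, together with $u\ge\Gamma*g$. When $|x|\le3/4$ we use $|x-y|\ge1/4$ and Lemma \ref{avg}. The result is
\[
\int_1^2\int_{B_r}\int_{B_{2r}\setminus B_r}\frac{f(x)g(y)}{|x-y|^2}\,dy\,dx\,dr\le C+C\int_{D_{1/4}}uf\le C .
\]
The same holds with $f$ and $g$ exchanged. By \eqref{cz} with $s=0$ and $d=1/4$, we also have $\int_1^2\max_{\partial B_r}(u+v)\,dr\le C$. Hence $\mathcal K(r)\le C$ for some $r\in(1,2)$. It remains to apply this to every dilation of $(u,v)$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T2}]
Take $r_k\to\infty$ with $\mathcal K(r_k)\le C$. Apply Lemma \ref{force} to the dilation by $r_k$ and return to the original variables. We obtain bounded numbers $T_k$ such that
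\[
F_k=(f-T_kr_k^{-b-2})_+\chi_{B_{r_k}},\qquad G_k=(g-T_kr_k^{-a-2})_+\chi_{B_{r_k}}
\]
satisfy $\mathcal F(F_k,G_k;e,\ell)\le Cr_k^{-1-\delta}\to0$. Also $F_k\to f$ and $G_k\to g$ in $L^1_\loc$. By Lemmas \ref{avg} and \ref{sym}, $f$ and $g$ are radially nonincreasing about a point $y_0$. Then $u$ and $v$ are radial about $y_0$, by the Riesz decomposition. If $y_0\ne0$, then $f$ and $g$ are bounded near the origin, so $\sigma_1=\sigma_2=0$ and the singularity is removable. The remaining assertions follow from Lemma \ref{rad}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{T3}]
We use $a,b$ as parameters, with $p=(b+2)/a$ and $q=(a+2)/b$. Fix $b\in(0,n-3)$ and let $a$ vary near $n-3-b$. The pair in the statement is a solution exactly when
\[
(-\Delta_S+a\hat a)\phi=\psi^q,\qquad(-\Delta_S+b\hat b)\psi=\phi^p\qquad\text{on }S^{n-1}.
\]
Equivalently, $\phi$ is a positive fixed point of
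\[
\mathcal T_a(\phi)=(-\Delta_S+a\hat a)^{-1}\big[\big((-\Delta_S+b\hat b)^{-1}\phi^p\big)^q\big].
\]
On positive continuous functions with a fixed axis of symmetry, this map is compact and $C^1$. Its only constant fixed point is $X_*$. The derivative there has the simple eigenvalues
\[
\Lambda_j=\frac{(a+2)(b+2)\hat a\hat b}{(\nu_j+a\hat a)(\nu_j+b\hat b)},\qquad \nu_j=j(j+n-2),\quad j\ge0,
\]
which decrease strictly in $j$. Since $\nu_1+a\hat a=(a+1)(\hat a+1)$, and likewise for $b$,
\[
\Lambda_1=\frac{(a+2)\hat b}{(a+1)(\hat b+1)}\cdot\frac{(b+2)\hat a}{(b+1)(\hat a+1)},\qquad\text{where }\hat b=a-\delta,\quad\hat a=b-\delta .
\]
Both factors are less than, equal to or greater than $1$ according as $\delta>-1$, $\delta=-1$ or $\delta<-1$. So the Leray--Schauder index of $X_*$ changes sign as $\delta$ crosses $-1$. By homotopy invariance, there are other fixed points arbitrarily close to $X_*$ for parameters arbitrarily close to the crossing. They are positive and nonconstant, which completes the proof.
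\end{proof}

\end{document}
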